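\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\title{On the orbital diameter of primitive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\pp}{\boxplus}
\newcommand{\mm}{\boxminus}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
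\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\begin{document}

\begin{abstract}
Let $P$ be a primitive permutation group of degree $n$ whose non-trivial subdegrees are all at least $n^{\delta}$. We show that the diameter of every orbital graph of $P$ is bounded in terms of $\delta$ alone. This characterises the classes of primitive groups of bounded orbital diameter, and settles the affine case of a problem of Liebeck, Macpherson and Tent. For affine groups the bound is $(2/\delta)^{C/\delta}$, in every dimension and characteristic. We also determine the finite linear groups all of whose non-zero orbits have power Fourier decay.
\end{abstract}

\maketitle

\section{Introduction}

The following solution of Waring's problem for small subgroups of a prime field was given by Glibichuk and Konyagin~\cite{GK} in 2007.

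\begin{thm}[Waring's problem modulo a prime]\label{gk}
Let $G$ be a subgroup of $\F_p^{\times}$ with $|G|\geq p^{\delta}$. Then every element of $\F_p$ is a sum of at most $C4^{1/\delta}$ elements of $G$, where $C$ is an absolute constant.
\end{thm}

This can be read as a statement about the permutation group $\F_p\rtimes G$. Let $P$ act transitively on a set $\Omega$ of size $n$. An \emph{orbital graph} of $P$ is a graph on $\Omega$ whose edges form a single $P$-orbit of unordered pairs. The \emph{non-trivial subdegrees} of $P$ are the sizes of the orbits of a stabiliser $P_\omega$ on $\Omega\setminus\{\omega\}$. By Higman's criterion, $P$ is primitive precisely when all its orbital graphs are connected. The largest of their diameters is then called the \emph{orbital diameter} of $P$. Theorem~\ref{gk} bounds the orbital diameter of $\F_p\rtimes G$ when its subdegrees are at least $p^\delta$.

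Liebeck, Macpherson and Tent~\cite{LMT} raised the problem of finding the classes of finite primitive groups with bounded orbital diameter. These are the classes whose ultraproducts are all primitive. They described such classes type by type, but their answer is one-sided for the \emph{affine} groups $V\rtimes G$, where $V=\F_p^d$ and $G\leq\GL(V)$ is irreducible. They found a necessary structural condition, called bounded classical type, and proved it sufficient when $G$ contains all scalars of the field involved. It is not sufficient in general. Mar\'oti and Skresanov~\cite{MS} settled the case where the dimension $d$ over the prime field is bounded, and the case $G\leq\F_q^\times$ is Waring's problem in $\F_q$, see \cite{CC}. To our knowledge, no necessary and sufficient condition was known for affine groups in general.

We show that the only obstruction to bounded diameter is the one given by counting paths.

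\begin{thm}[Large subdegrees imply bounded diameter]\label{main}
For every $\delta\in(0,1]$ there exists $D=D(\delta)$ with the following property. If $P$ is a primitive permutation group of degree $n$, and every non-trivial subdegree of $P$ is at least $n^{\delta}$, then $P$ has orbital diameter at most $D$.
\end{thm}

\begin{cor}\label{classes}
A class of finite primitive permutation groups has bounded orbital diameter if and only if there exists $\delta>0$ such that, in every member of sufficiently large degree $n$, all non-trivial subdegrees are at least $n^\delta$.
\end{cor}

\begin{proof}
Sufficiency is Theorem~\ref{main}. Conversely, a subdegree $s$ gives an orbital graph of valency at most $2s$. If this graph has diameter at most $D$, then $n\leq(2s+1)^D$, and so $s\geq n^{1/(2D)}$ for large $n$.
\end{proof}

For groups which are not affine, Theorem~\ref{main} follows fairly quickly from \cite{LMT} and the product theorem of \cite{BGT,PS}. The substance is in the affine case, where the bound is explicit.

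\begin{thm}[Explicit bound for affine groups]\label{affine}
There is an absolute constant $C$ such that the following holds for all primes $p$, all $d\geq1$ and all $\delta\in(0,1]$. Let $V=\F_p^d$, and let $G\leq\GL(V)$ be an irreducible group whose non-zero orbits all have size at least $|V|^\delta$. Then, for every non-zero orbit $O$, every element of $V$ is a sum of at most $(2/\delta)^{C/\delta}$ elements of $O$.
\end{thm}

The bound is optimal up to a factor $\log(2/\delta)$ in the exponent, and the hypothesis is needed for all the orbits.

\begin{example}
For $G=\{\pm1\}\leq\F_p^\times$ one may take $\delta=1/\log_2p$. The number of summands required is $(p-1)/2=(2^{1/\delta}-1)/2$.

Next, let $d=\lfloor\sqrt p\rfloor$ and let $G$ be the group of signed permutation matrices. The orbit $O$ of $(1,2,\dots,d)$ has size $2^dd!=|V|^{1/2+o(1)}$. Looking at one coordinate, we see that at least $(p-1)/(2d)$ summands from $O$ are required. So one large orbit need not generate $V$ quickly. In this respect orbits differ from conjugacy classes in finite simple groups \cite{LS}.
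\end{example}

Our second result concerns the Fourier transforms of orbits, that is, the eigenvalues of the directed orbital graphs. For $G\leq\GL(V)$, put
\[
\iota(G):=\min\{|G:G_0| : G_0\leq G \text{ is trivial or reducible on } V\}.
\]

\begin{thm}[Fourier decay for orbits of linear groups]\label{second}
Let $\delta\in(0,1]$, and let $V=\F_p^d$, with $|V|$ sufficiently large in terms of $\delta$. If $G\leq\GL(V)$ satisfies $\iota(G)\geq|V|^\delta$, then
\begin{equation}\label{decay}
\Big|\frac1{|G|}\sum_{g\in G}\xi(gv)\Big|\leq|V|^{-\tau}
\end{equation}
for all non-zero $v\in V$ and all non-trivial characters $\xi$ of $V$. One may take $\tau=\exp(-\exp(C/\delta))$, with $C$ absolute.
\end{thm}

For $d=1$ this is the theorem of Bourgain, Glibichuk and Konyagin~\cite{BGK}, and for abelian $G$ it is due to Bourgain and Chang~\cite{BC}. Better values of $\tau$ are known for $d=1$, see \cite{Sh}. What is new is that $G$ is arbitrary and $\tau$ depends on neither $p$ nor $d$.

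\begin{remark}
The hypothesis of Theorem~\ref{second} is necessary. Let $\beta$ be the maximum of the left-hand side of \eqref{decay}. Suppose that $G_0$ preserves a proper subspace $W\neq0$. Passing to the dual action if needed, we may assume $|W|\leq|V|^{1/2}$. Take a non-zero $v\in W$ and average over the characters which are trivial on $W$. This gives $|G:G_0|^{-1}\leq|V|^{-1/2}+\beta$. Plancherel's formula gives $|G|^{-1}\leq|V|^{-1}+\beta^2$. Hence $\beta\geq\iota(G)^{-1}-|V|^{-1/2}$.
\end{remark}

The strategy for Theorem~\ref{second} comes from the work of Orponen, de Saxc\'e and Shmerkin~\cite{OSS} on multiplicative convolutions of measures on the real line, which in turn builds on \cite{BGK}. They use a combinatorial expansion statement to show that a bounded \emph{additive} convolution power of a multiplicative convolution is very flat. A bilinear $L^2$ estimate then applies, and the Cauchy--Schwarz inequality removes the additive convolutions. We treat the uniform measure on an orbit in the same way, as the multiplicative convolution of the Haar measure on $G$ with a point mass. The expansion statement of \cite{OSS} rests on radial projections, and the sum-product theorem behind \cite{BGK} concerns fields. Our substitute is Proposition~\ref{growth}, which holds for every irreducible group.

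The classification of finite simple groups is used in Lemma~\ref{duality} and in \S\ref{sec:other}. Theorem~\ref{second} does not depend on it. Neither does Theorem~\ref{affine}, if one assumes the same lower bound for the orbits on the dual space.

\subsection*{Notation}

Logarithms are in base $2$. Implicit constants are absolute unless we say otherwise. Throughout, $V=\F_p^d$, and $V^*$ is its group of characters, written additively and identified with the dual space. We write $s(G)$ and $s^*(G)$ for the smallest size of a non-zero $G$-orbit on $V$ and on $V^*$. The $k$-fold sumset of $A\subset V$ is $kA$.

For probability measures $\mu,\nu$ on $V$, the laws of $X+Y$ and $X-Y$, with $X\sim\mu$ and $Y\sim\nu$ independent, are denoted by $\mu\pp\nu$ and $\mu\mm\nu$. We set $\hat\mu(\xi)=\sum_v\mu(v)\xi(v)$ and $\|\mu\|_2^2=\sum_v\mu(v)^2$. Shannon entropy is $\HH$, mutual information is $\II$, and the Ruzsa distance is
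\[
\dd(\mu,\nu):=\HH(\mu\mm\nu)-\tfrac12\HH(\mu)-\tfrac12\HH(\nu).
\]
It is symmetric, satisfies the triangle inequality, and is at least $\frac12|\HH(\mu)-\HH(\nu)|$. It vanishes exactly when $\mu$ and $\nu$ are uniform on cosets of the same subgroup. See \cite{Tao,GMT} for these facts, and \cite{TV} for the inequalities of Ruzsa and Pl\"unnecke and the Balog--Szemer\'edi--Gowers theorem.

\subsection*{Sketch of proof of Theorem~\ref{affine}}

The main task is to show that a $G$-invariant measure $\mu$ of intermediate entropy has doubling $\dd(\mu,\mu)\gtrsim\log s(G)$. Let $X,X'$ be independent with law $\mu$. The variable $X-X'$ has more entropy than $X$, and $X$ conditioned on $X-X'$ has less, by the same amount. On average, these two operations do not increase the doubling. We apply them repeatedly at random, keeping track of the conditioning so that invariance is not lost.

The entropy is then a martingale, and the doubling is a supermartingale. In the limit we see an invariant subgroup, which is $0$ or $V$. If the initial doubling is small, some trajectory therefore descends to entropy zero in small steps. On the way it meets an invariant object with small doubling and small, but not negligible, entropy. From this object we extract an orbit of size less than $s(G)$, which is absurd.

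It follows that a bounded sumset of $O$ has size close to $|V|$ on the logarithmic scale. The $L^2$ estimate finishes the proof, provided that the orbits on $V^*$ are also large. This last point is checked separately.

\subsection*{Sketch of proof of Theorem~\ref{second}}

Here we need to flatten $L^2$ norms rather than entropy. If flattening stalls, we find an approximate group $A$ which is almost preserved by a proportion $|V|^{-\epsilon}$ of the elements of $G$. These elements need not form a subgroup. We intersect $A$ with its images under $G$ until every $g\in G$ moves it either very little or a lot. The elements of the first kind then do form a subgroup of small index, and the entropy estimate applies to that subgroup.

\section{The bilinear estimate}

For probability measures $\mu$ on $V$ and $\nu$ on $V^*$, let
\[
B(\mu,\nu):=\sum_{v,\xi}\mu(v)\nu(\xi)\xi(v).
\]
The next lemma is the finite counterpart of the base case and of the exchange of sums and products in \cite{OSS}.

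\begin{lemma}\label{bilinear}
One has $|B(\mu,\nu)|\leq|V|^{1/2}\|\mu\|_2\|\nu\|_2$ and $|B(\mu,\nu)|^4\leq B(\mu\mm\mu,\nu\mm\nu)$.
\end{lemma}

\begin{proof}
Write $B(\mu,\nu)=\sum_\xi\nu(\xi)\hat\mu(\xi)$. The first bound follows from Cauchy--Schwarz and Plancherel. Cauchy--Schwarz also gives $|B(\mu,\nu)|^2\leq\sum_\xi\nu(\xi)|\hat\mu(\xi)|^2=B(\mu\mm\mu,\nu)$. Repeating this in the other variable gives the second bound.
\end{proof}

\begin{cor}\label{fourfold}
If $A\subset V$ is $G$-invariant and $|A|\geq|V|/\sqrt{s^*(G)}$, then $4A=V$.
\end{cor}

\begin{proof}
Let $\mu$ be uniform on $A$, and let $r=|V|/|A|$. For $\xi\neq0$, we have $\hat\mu(\xi)=B(\mu,\nu)$, where $\nu$ is uniform on the orbit of $\xi$. So $|\hat\mu(\xi)|^2\leq r/s^*(G)\leq1/r$. Since $\sum_{\xi\neq0}|\hat\mu(\xi)|^2=r-1$, we get $\sum_{\xi\neq0}|\hat\mu(\xi)|^4<1$. By Fourier inversion, $\mu^{\pp4}$ is positive everywhere.
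\end{proof}

\section{Entropy of additive convolutions of invariant measures}

All our theorems depend on the following expansion estimate.

\begin{proposition}[Entropy growth]\label{growth}
Let $G\leq\GL(V)$ be irreducible, and let $200\leq m\leq\log s(G)$. If $\mu$ is a probability measure on $V$ with $\HH(\mu)\geq m/10$, then
\[
\frac1{|G|}\sum_{g\in G}\dd(\mu,g\mu)\geq\frac m{1000}\Big(1-\frac{\HH(\mu)}{\log|V|}\Big).
\]
\end{proposition}

The random process in the proof is Ar\i kan's channel polarisation~\cite{Ar}. Its convergence in prime fields is studied in \cite{STA}. Lemma~\ref{fibring} is the fibring inequality of Green, Manners and Tao~\cite{GMT}, applied as in the proof of Marton's conjecture~\cite{GGMT}. Entropic doubling was combined with a symmetry group in \cite{ASSV}, in the study of Reed--Muller codes.

\begin{definition}
An \emph{ensemble} is a finitely supported probability distribution $\Lambda$ on the set of probability measures on $V$. It is \emph{invariant} if it is preserved by $F\mapsto gF$ for each $g\in G$. With $F,F'\sim\Lambda$ independent, its \emph{entropy} and \emph{doubling} are
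\[
h(\Lambda):=\E\,\HH(F)\quad\text{and}\quad\kappa(\Lambda):=\E\,\dd(F,F').
\]
Given $F,F'$, draw $Y\sim F$ and $Y'\sim F'$ independently. We let $\Lambda^+$ be the distribution of $F\mm F'$. We let $\Lambda^-$ be the distribution of the conditional law of $Y$ given $(F,F',Y-Y')$.
\end{definition}

If $\Lambda$ is invariant, then so are $\Lambda^+$ and $\Lambda^-$. The definition of $\dd$ and the chain rule give
\begin{equation}\label{martingale}
h(\Lambda^{\pm})=h(\Lambda)\pm\kappa(\Lambda).
\end{equation}

\begin{lemma}\label{fibring}
Every ensemble satisfies $\kappa(\Lambda^+)+\kappa(\Lambda^-)\leq2\kappa(\Lambda)$.
\end{lemma}

\begin{proof}
Take independent copies $(F_i,Y_i)$, $1\leq i\leq4$, of $(F,Y)$, and put $S=Y_1-Y_2-Y_3+Y_4$. With all entropies conditioned on $F_1,\dots,F_4$,
\begin{align*}
2h(\Lambda^+)&=\HH(Y_1-Y_3,\,Y_2-Y_4)=\HH(S)+\HH(Y_1-Y_3\mid S)\\
&\geq\HH(S)+\HH(Y_1-Y_3\mid Y_1-Y_2,\,Y_3-Y_4)=h((\Lambda^{+})^+)+h((\Lambda^{-})^+).
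\end{align*}
Now subtract $2h(\Lambda)=h(\Lambda^+)+h(\Lambda^-)$ and use \eqref{martingale}.
\end{proof}

An invariant ensemble of small entropy may consist of very many different measures. Even so, small doubling forces a small orbit.

\begin{lemma}[Small ensembles give small orbits]\label{smallorbit}
Let $\Lambda$ be an invariant ensemble with entropy $h$ and doubling $\kappa<h$. Then
\[
\Big(1-\frac{8\kappa+2}{h-\kappa}\Big)\log s(G)\leq4h.
\]
\end{lemma}

\begin{proof}
Let $(\tilde Y,\tilde Y')$ be a conditionally independent copy of $(Y,Y')$ given $(F,F',Y-Y')$, and set
\[
Z:=Y-\tilde Y=Y'-\tilde Y'.
\]
The two expressions for $Z$ show that $\HH(Z\mid F)\leq2h$ and $\HH(Z\mid F')\leq2h$. Since $F$ and $F'$ are independent,
\[
\II(Z;F)\leq\II(Z,F';F)=\II(Z;F\mid F')\leq\HH(Z\mid F').
\]
Thus $\HH(Z)\leq4h$, with no conditioning. The law of $Z$ is $G$-invariant, so it is uniform on each orbit, and therefore
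\begin{equation}\label{zbound}
\PP(Z\neq0)\log s(G)\leq4h.
\end{equation}

It remains to bound $\PP(Z=0)$. Let $\phi$ be any probability measure on $V$, and let $x$ be an atom of largest mass $\theta=\theta(\phi)$. Let $b$ be the entropy of $\phi$ conditioned on $V\setminus\{x\}$, with $b=0$ if $\theta=1$. Then $\HH(\phi)\leq1+(1-\theta)b$. Conditioning on which of two independent samples are equal to $x$, we find
\[
\HH(\phi\mm\phi)\geq(1-\theta^2)b\geq(1+\theta)(\HH(\phi)-1).
\]
Hence $\theta(\phi)\HH(\phi)\leq\dd(\phi,\phi)+2$.

Now let $\phi,\phi'\sim\Lambda^-$ be independent. Lemma~\ref{fibring} gives $\E\,\dd(\phi,\phi')\leq2\kappa$. Both $\dd(\phi,\phi)$ and $|\HH(\phi)-\HH(\phi')|$ are at most $2\dd(\phi,\phi')$. It follows that
\[
(h-\kappa)\,\E\,\theta(\phi)=\E\big[\theta(\phi)\HH(\phi')\big]\leq\E\big[\theta(\phi)\HH(\phi)\big]+4\kappa\leq8\kappa+2.
\]
Since $\PP(Z=0)=\E\|\phi\|_2^2\leq\E\,\theta(\phi)$, the lemma follows from \eqref{zbound}.
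\end{proof}

\begin{proof}[Proof of Proposition~\ref{growth}]
Let $\Lambda_0$ be the distribution of $g\mu$, with $g$ uniform in $G$. This ensemble is invariant, it has entropy $\HH(\mu)$, and its doubling is the average to be estimated. Let $\Lambda_{t+1}$ be $\Lambda_t^+$ or $\Lambda_t^-$, according to independent fair coins. Write $h_t=h(\Lambda_t)$ and $\kappa_t=\kappa(\Lambda_t)$.

By \eqref{martingale}, $(h_t)$ is a bounded martingale, so it converges almost surely to a limit $h_\infty$. In particular $\kappa_t=|h_{t+1}-h_t|\to0$. Fix a trajectory on which this happens, and let $\Lambda_\infty$ be a weak limit point of $(\Lambda_t)$. This is a $G$-invariant probability distribution on the compact simplex of measures on $V$. Since $\dd$ is continuous and non-negative, it vanishes on all pairs in the support of $\Lambda_\infty$. So all measures in the support are uniform on cosets of one subgroup $W$. This subgroup is $G$-invariant, and $h_\infty=\log|W|$. By irreducibility, $h_\infty\in\{0,\log|V|\}$. Taking expectations,
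\begin{equation}\label{tozero}
\PP(h_\infty=0)=1-\HH(\mu)/\log|V|.
\end{equation}

No invariant ensemble can have $h\in[m/20,m/10]$ and $\kappa\leq m/1000$. Indeed, as $m\geq200$, we would have $(8\kappa+2)/(h-\kappa)\leq18/49$, and Lemma~\ref{smallorbit} would give $m/2\leq4h\leq2m/5$. But a sequence which starts at $h_0\geq m/10$ and tends to $0$ in steps of size at most $m/1000$ must visit $[m/20,m/10]$. So $h_\infty=0$ implies $\sup_t\kappa_t>m/1000$. By Lemma~\ref{fibring}, $(\kappa_t)$ is a non-negative supermartingale, and the maximal inequality yields
\[
\PP(h_\infty=0)\leq\PP\big(\sup_t\kappa_t>m/1000\big)\leq1000\kappa_0/m.
\]
Comparing with \eqref{tozero} completes the proof.
\end{proof}

\section{Bounds on the diameter}

\subsection{Orbits on the dual space}

Corollary~\ref{fourfold} needs a lower bound for $s^*(G)$, whereas Theorem~\ref{affine} only assumes one for $s(G)$. The following lemma closes this gap. Its proof is the usual analysis of primitive linear groups. We refer to \cite[Chapter 5]{KL} for the facts about quasisimple groups which it uses.

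\begin{lemma}\label{duality}
There is an absolute constant $c>0$ with the following property. If $G\leq\GL(V)$ is irreducible, $\delta\in(0,1]$, and $s:=s(G)\geq\max\{|V|^\delta,(\log|V|)^4\}$, then $s^*(G)\geq s^{c\delta^4}$.
\end{lemma}

\begin{proof}
\noindent\underline{Step 1: Reduction to primitive groups of large dimension.}
Choose a decomposition $V=V_1\oplus\dots\oplus V_k$ into non-zero subspaces permuted by $G$, with $k$ maximal. The stabiliser of $V_1$ induces on it an irreducible group $G_1$ which is primitive, that is, permutes no non-trivial direct sum decomposition. We have $s^*(G)\geq s^*(G_1)$ and $s(G_1)\geq s/k\geq s^{3/4}$. We replace $(G,V)$ by $(G_1,V_1)$ and keep the number $s$. So now $G$ is primitive, $s(G)\geq s^{3/4}\geq|V|^{\delta/2}$, and $\log|V|\leq s^{1/4}$.

Let $\F_q\subset\End(V)$ be maximal among the subfields normalised by $G$. Let $e=\dim_{\F_q}V$, and let $G^0$ be the centraliser of $\F_q$ in $G$, so that $|G:G^0|\leq\log q$. Every non-zero orbit on $V^*$ contains an $\F_q$-basis, and an element of $G^0$ is determined by the image of that basis. Hence $s^*(G)^e\geq|G^0|\geq s^{1/2}$. This proves the lemma if $e\leq C\delta^{-4}$, for any fixed $C$. We may therefore assume that $e$ exceeds a large absolute constant and that
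\begin{equation}\label{bigorbits}
|G|\geq s(G)\geq q^{e^{3/4}}.
\end{equation}

\smallskip
\noindent\underline{Step 2: Normal subgroups.}
Let $N\leq G^0$ be normal in $G$, and let $\cA\subset\End(V)$ be its $\F_q$-span. The algebra $\cA$ is normalised by $G$. It is semisimple because $G$ is irreducible, and simple because $G$ is primitive. Its centre is $\F_q$, by maximality. So $\cA\cong M_a(\F_q)$ for some $a=a(N)$. In particular, if $N$ is abelian then it consists of scalars.

Write $V=W\otimes_{\F_q}U$, where $W$ is the simple $\cA$-module and $\dim U=b=e/a$. The non-zero pure tensors are the vectors $v$ with $\dim\cA v=a$, so they form a $G$-invariant set. There are at most $q^{a+b}$ of them. By \eqref{bigorbits}, $a+b\geq e^{3/4}$, so $\min\{a,b\}\leq t:=2e^{1/4}$. Call $N$ \emph{small} if $a(N)\leq t$. If $N$ and $N'$ are small, then $a(NN')\leq t^2<e/t$, so $NN'$ is small too.

The generalised Fitting subgroup of $G^0$ contains its centraliser, which therefore consists of scalars. If this subgroup were small, the action of $G^0$ on its span would give $|G|\leq q^{t^2}\log q$, contradicting \eqref{bigorbits}. So there is a normal subgroup $N$ which is not small, and which is either nilpotent or the product $L_1\cdots L_r$ of a $G$-conjugacy class of components of $G^0$. Its centraliser in $G^0$ lies in $\GL(U)$, and $b\leq t$. If $J$ is the image of $G^0$ in $\Aut(N)$, then
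\begin{equation}\label{order}
|G|\leq q^{t^2+1}|J|.
\end{equation}

Suppose that $N$ is nilpotent. Its characteristic abelian subgroups are scalar, so $N$ has class at most $2$ and its centre $Z$ is scalar. Representatives of the cosets of $Z$ are eigenvectors for the conjugation action of $N$ on $\cA$, with distinct characters. So $|N/Z|\leq e^2$, and
\[
|J|\leq|\Aut(N/Z)|\cdot|\operatorname{Hom}(N/Z,Z)|\leq2^{O(\log^2e)}.
\]
This contradicts \eqref{bigorbits} and \eqref{order}.

Suppose that $N=L_1\cdots L_r$ with $r\geq2$. The spans of the $L_i$ commute and generate $\cA$, so they are central simple, and $W=W_1\otimes\dots\otimes W_r$ with $2\leq\dim W_i=a^{1/r}\leq\sqrt e$. The non-zero tensors $w_1\otimes\dots\otimes w_r\otimes u$ are the vectors which generate a simple $\F_qL_i$-module for every $i$. They form a $G$-invariant set of size at most $q^{\sqrt e\log e+t}$, which again contradicts \eqref{bigorbits}.

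\smallskip
\noindent\underline{Step 3: The quasisimple case.}
We have shown that $N=L$ is quasisimple. Since $|\Out(L)|\lesssim\log|L|\leq e^2\log q$, inequalities \eqref{bigorbits} and \eqref{order} give $|G:L|\leq s(G)^{1/2}$. So every non-zero $L$-orbit on $W$ has size at least $s(G)^{1/2}$, and $\log|L|\geq e^{3/4}/2$.

This excludes the sporadic groups and the exceptional covers. It also excludes the groups of Lie type in characteristic other than $p$ and the double covers of alternating groups. For those, the lower bounds of Landazuri--Seitz and Wagner on the degrees of faithful representations give $\log|L|\lesssim\log^2e$. Thus $L$ is an alternating group, or a quotient of a simply connected group of Lie type in characteristic $p$. In the second case we replace $L$ by that simply connected group.

In both cases, $W^*$ is isomorphic to the twist of $W$ by an automorphism of $L$. For alternating groups, this follows from Clifford's theorem and the self-duality of the irreducible modules of symmetric groups. For groups of Lie type, the dual of the module of highest weight $\lambda$ has highest weight $-w_0\lambda$, and $-w_0$ is trivial or induced by a graph automorphism. So $L$ has the same orbit sizes on $W^*$ as on $W$. As $V^*$ is a direct sum of copies of $W^*$, we conclude that $s^*(G)\geq s(G)^{1/2}\geq s^{3/8}$.
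\end{proof}

\subsection{Affine groups}

\begin{proof}[Proof of Theorem~\ref{affine}]
Since $O$ generates $V$, at most $|V|$ summands are ever needed. So we may assume $|V|^\delta\geq(2/\delta)^{200}$. Then $m:=\delta\log|V|\geq200$ and $|V|^\delta\geq(\log|V|)^4$. Lemma~\ref{duality} gives $s^*(G)\geq|V|^{c\delta^5}$.

Let $\mu_0$ be uniform on $O$, and let $\mu_{j+1}=\mu_j\pp\mu_j$. These measures are $G$-invariant and have entropy at least $m$. Put $u_j=1-\HH(\mu_j)/\log|V|$. By Proposition~\ref{growth}, and the triangle inequality through the reflection of $\mu_j$,
\[
\frac{mu_j}{1000}\leq\dd(\mu_j,\mu_j)\leq2\big(\HH(\mu_{j+1})-\HH(\mu_j)\big).
\]
This says that $u_{j+1}\leq(1-\delta/2000)u_j$. Hence $u_j\leq c\delta^5/2$ for some $j\lesssim\delta^{-1}\log(2/\delta)$. The support $A=2^jO$ of $\mu_j$ then satisfies
\[
|A|\geq|V|^{1-u_j}\geq|V|/\sqrt{s^*(G)}.
\]
By Corollary~\ref{fourfold}, $2^{j+2}O=V$.
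\end{proof}

\subsection{The other primitive groups}\label{sec:other}

We need three known results.

\begin{enumerate}
\item[(a)] Let $T$ be a finite simple group of Lie type of rank at most $r$. If $B$ generates $T$, then $B^3=T$ or $|B^3|\geq|B|^{1+\epsilon}$, where $\epsilon=\epsilon(r)>0$ \cite{BGT,PS}. Every non-trivial conjugacy class of $T$ has a power equal to $T$, with exponent bounded in terms of $r$ \cite{LS}.
\item[(b)] Let $Q$ be an almost simple primitive group on a set $\Delta$. Suppose that its socle is $A_m$ and $|\Delta|\leq m^t$, or that its socle is classical of dimension $m$ over $\F_q$ and $|\Delta|\leq q^{tm}$. If $m$ is large in terms of $t$, then the orbital diameter of $Q$ is bounded in terms of $t$. Indeed, by \cite[Theorem 5.2A]{DM} and \cite{Li}, the action is on subsets of bounded size, on subspaces or pairs of subspaces of bounded dimension or codimension, or on quadratic forms (for symplectic groups in characteristic $2$). These standard actions have bounded orbital diameter by \cite{LMT}.
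\item[(c)] A primitive group $P$ of degree $n$ which is not affine has socle $N=T_1\times\dots\times T_k\cong T^k$, with $T$ non-abelian simple. Either $n\geq|T|^{k/2}$, or $P\leq Q\wr S_k$ acts on $\Omega=\Delta^k$ and permutes the coordinates transitively. In the latter case, the stabiliser of a coordinate induces on $\Delta$ an almost simple primitive group $Q$ with socle $T$. This is part of the O'Nan--Scott theorem, see \cite[Chapter 4]{DM}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{main}]
In this proof, ``bounded'' and ``large'' refer to constants depending only on $\delta$. We may assume that $n$ is large. By Theorem~\ref{affine}, we may also assume that $P$ is as in (c). Note that $k\leq\log n$. Fix an orbital graph $\Gamma$.

Let $\gamma(T)$ be the smallest size of an $\Aut(T)$-orbit on $T\setminus\{1\}$. Take $x\in T_1$ in such an orbit, and a point $\omega$ moved by $x$. For $h\in P_\omega$ we have $hx\omega=hxh^{-1}\omega$, so the $P_\omega$-orbit of $x\omega$ has size at most $k\gamma(T)$. Hence
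\begin{equation}\label{classbound}
n^{\delta/2}\leq\gamma(T).
\end{equation}
In particular $|T|$ is large, and there are two cases.

\smallskip
\noindent\underline{Case 1: $T$ is $A_m$, or is classical of dimension $m$ over $\F_q$, with $m$ large.}
Using $3$-cycles or root elements, $\gamma(T)\leq m^3$ or $\gamma(T)\leq q^{O(m)}$ respectively. By \eqref{classbound}, $n<|T|^{1/2}$, so $\Omega=\Delta^k$. Since $|\Delta|\geq m$ or $|\Delta|\geq q^{m/2}$ respectively, $k$ is bounded. By (b), the orbital diameter $D_0$ of $Q$ is bounded.

Choose an edge $\{\omega,\omega'\}$ of $\Gamma$ whose endpoints have distinct first coordinates $\alpha,\beta$. The stabilisers $T_\alpha$ and $T_\beta$ are distinct, since $Q$ is primitive and $T$ is not regular on $\Delta$. So some $y\in T_1$ fixes $\beta$ and moves $\alpha$. Both $\omega$ and $y\omega$ are neighbours of $\omega'$, and they differ only in the first coordinate. The $P$-orbit of $\{\omega,y\omega\}$ contains every pair which agrees outside the first coordinate and whose first coordinates form a pair in the $Q$-orbit of $\{\alpha,y\alpha\}$. This is because $T_2\times\dots\times T_k$ is transitive on $\Delta^{k-1}$. So two points which differ only in the first coordinate are at distance at most $2D_0$. The same holds for each coordinate, and $\Gamma$ has diameter at most $2kD_0$.

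\smallskip
\noindent\underline{Case 2: $T$ is of Lie type and has bounded rank.}
Here $n\geq|T|^{ck}$ for some $c=c(\delta)>0$, so $k$ is bounded by \eqref{classbound}. Fix $\omega$, and let $B$ be the set of $x\in N$ such that $x\omega$ is equal or adjacent to $\omega$. Then $B$ is symmetric, contains $N_\omega$, and is normalised by $P_\omega$. Since $N$ is transitive and $\Gamma$ is connected, $B$ generates $N$, and $|B|\geq n^\delta$. It suffices to prove that a bounded power of $B$ equals $N$.

Either $P_\omega$ permutes the $T_i$ transitively, or $P$ has two regular minimal normal subgroups and $N_\omega$ projects onto every $T_i$. In both cases, the projection of $B$ to each $T_i$ is a generating set of size at least $|B|^{1/k}\geq|T|^{c\delta}$. By (a), a bounded power of $B$ projects onto each $T_i$.

Suppose that such a power also projects onto $T_1\times\dots\times T_i$, and let $S$ be its image in $T_1\times\dots\times T_{i+1}$. If $S^3\cap T_{i+1}$ were trivial, then $S$ would be a subgroup meeting $T_{i+1}$ trivially, although $S$ generates. So $S^3$ contains a non-trivial $y\in T_{i+1}$, and $S^5$ contains the conjugacy class of $y$. By (a), a bounded power of $S$ equals $T_1\times\dots\times T_{i+1}$. Induction on $i$ finishes the proof.
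\end{proof}

\section{Almost invariant sets}

For Theorem~\ref{second}, we need a version of Proposition~\ref{growth} which applies when only a small proportion of $G$ preserves the set. Let $A\subset V$ be symmetric and non-empty, and write
\[
\rho_A(g):=\log\frac{|A+gA|}{|A|},\qquad g\in G.
\]
Then $\rho_A(g^{-1})=\rho_A(g)$, and Ruzsa's triangle inequality gives
\begin{equation}\label{subadd}
\rho_A(gh)\leq\rho_A(g)+\rho_A(h).
\end{equation}

\begin{definition}
Let $K\geq2$. The set $A$ is \emph{$K$-stable} if $\rho_A(g)\leq\log K$ for at least $|G|/K$ elements $g\in G$.
\end{definition}

\begin{proposition}\label{nostable}
Let $\delta\in(0,1]$, $\eta=\delta/10^5$ and $\epsilon=30^{-2/\eta}\eta/60$. Assume that $\iota(G)\geq|V|^\delta$, and that $|V|$ is sufficiently large in terms of $\delta$. Then there is no $|V|^\epsilon$-stable set $A$ with $|V|^\epsilon<|A|\leq|V|^{3/4}$.
\end{proposition}

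The stabiliser of a non-zero vector or character is trivial or reducible. Therefore
\begin{equation}\label{iota}
\min\{s(G),s^*(G)\}\geq\iota(G).
\end{equation}
We begin with two lemmas on stable sets.

\begin{lemma}\label{gap}
If $A$ is $K$-stable and $|A|>K$, then $|A|\geq s(G)^{1/5}$.
\end{lemma}

\begin{proof}
If $\rho_A(g)\leq\log K$, then $|A+gA|<|A|^2$, so $g$ maps some non-zero element of $2A$ into $2A$. At most $|G|/s(G)$ elements of $G$ send a given non-zero vector to a given vector. Hence $|G|/K\leq|A|^4|G|/s(G)$.
\end{proof}

\begin{lemma}\label{intersect}
Let $A$ be $K$-stable and $u\in G$. Then $A'=2A\cap2uA$ is $K^{30}$-stable, and
\[
0\leq\log|A'|-\log|A|+\rho_A(u)\leq30\log K.
\]
\end{lemma}

\begin{proof}
Put $N=|A|^2/|A+uA|$. Some vector has at least $N$ representations $a+ub$ with $a,b\in A$. Subtracting a fixed one from each of them shows that $|A'|\geq N$.

Let $R=\{g:\rho_A(g)\leq\log K\}$. By averaging, there is $w\in G$ such that $S=R\cap wuRu^{-1}$ has size at least $|G|/K^2$. Fix $g\in S^{-1}S$. By \eqref{subadd}, the numbers $\rho_A(1)$, $\rho_A(g)$ and $\rho_A(u^{-1}gu)$ are at most $2\log K$. Thus $|A+(A\cup gA)|\leq2K^2|A|$, and likewise for $uA$. Pl\"unnecke's inequality gives
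\[
|3A+2gA|\leq K^{15}|A|\quad\text{and}\quad|3uA+2guA|\leq K^{15}|A|.
\]
Choose one representation $a+ub$ for each element of $A+uA$. The map $(a+ub,x)\mapsto(a+x,ub-x)$ is an injection from $(A+uA)\times(A'+gA')$ to $(3A+2gA)\times(3uA+2guA)$. Consequently
\[
N\leq|A'|\leq|A'+gA'|\leq K^{30}N,
\]
and both assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nostable}]
Write $\ell=\log|V|$ and $K_i=|V|^{30^i\epsilon}$. Note that $30\log K_i\leq\eta\ell/2$ for $i\leq2/\eta$. Suppose that $A_0$ is a counterexample. We construct $K_i$-stable sets $A_i$ such that
\begin{equation}\label{sizes}
\delta\ell/5\leq\log|A_i|\leq(3/4-i\eta/2)\ell.
\end{equation}
For $i=0$ this follows from Lemma~\ref{gap} and \eqref{iota}. Observe that \eqref{sizes} forces $i+1\leq2/\eta$.

Suppose that some $u\in G$ satisfies $\eta\ell<\rho_{A_i}(u)\leq2\eta\ell$, and set $A_{i+1}=2A_i\cap2uA_i$. By Lemma~\ref{intersect}, this set is $K_{i+1}$-stable, and
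\[
\log K_{i+1}<(\delta/5-2\eta)\ell\leq\log|A_{i+1}|\leq\log|A_i|-\eta\ell/2.
\]
Lemma~\ref{gap} restores the lower bound in \eqref{sizes}, so the construction continues.

It must stop, say at $A=A_i$. Then $\rho_A$ takes no value in $(\eta\ell,2\eta\ell]$. By \eqref{subadd},
\[
G_0:=\{g\in G:\rho_A(g)\leq\eta\ell\}
\]
is a subgroup. Its index is at most $K_i\leq|V|^{\delta/2}$, because $A$ is $K_i$-stable. So $G_0$ is irreducible, and $s(G_0)\geq|V|^{\delta/2}$. Apply Proposition~\ref{growth} to $G_0$ and the uniform measure $\mu$ on $A$, with $m=\delta\ell/2$. Since $\dd(\mu,g\mu)\leq\rho_A(g)$, we obtain $\eta\ell\geq\delta\ell/8000$. This contradicts the choice of $\eta$.
\end{proof}

\section{Fourier decay for orbits}

In this section $G$ and $V$ are as in Theorem~\ref{second}, and $\epsilon$ is as in Proposition~\ref{nostable}.

\subsection{Flattening lemma}

We pass from sets to measures through level sets, as in \cite{BGK,OSS}.

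\begin{lemma}\label{flatten}
Let $\epsilon'=\epsilon/C$, with $C$ a sufficiently large absolute constant. If $\mu$ is a $G$-invariant probability measure on $V$ with $|V|^{-2/3}\leq\|\mu\|_2^2\leq|V|^{-\delta}$, then
\[
\|\mu\mm\mu\|_2^2\leq|V|^{-\epsilon'}\|\mu\|_2^2.
\]
\end{lemma}

\begin{proof}
Put $N=\|\mu\|_2^{-2}$ and $M=64|V|^{\epsilon'}$. Suppose that the conclusion fails, so that $\|\mu\pp\mu\|_2=\|\mu\mm\mu\|_2>8(MN)^{-1/2}$. The set
\[
E:=\{v:1/(MN)\leq\mu(v)\leq M/N\}
\]
is $G$-invariant, and $|E|\leq MN$. The part of $\mu$ below this range has $L^2$ norm at most $(MN)^{-1/2}$. The part above it has mass at most $1/M$. By Young's inequality, $\|(\mu-\mu|_E)\pp\mu\|_2\leq2(MN)^{-1/2}$. Therefore $\|\mu|_E\pp\mu|_E\|_2\geq(MN)^{-1/2}$, and
\[
|E|^3\geq\|\mathbf 1_E\pp\mathbf 1_E\|_2^2\geq M^{-5}N^3\geq M^{-8}|E|^3.
\]

By the Balog--Szemer\'edi--Gowers theorem, there is $E'\subset E$ with $\alpha:=|E'|/|E|\geq M^{-O(1)}$ and $|E'-E'|\leq M^{O(1)}|E'|$. All the sets $gE'$ lie in $E$. So, by Cauchy--Schwarz, the average of $|E'\cap gE'|$ over $G$ is at least $\alpha|E'|$. Hence $|E'\cap gE'|\geq\alpha|E'|/2$ for at least $\alpha|G|/2$ elements $g$. For these, Ruzsa's triangle inequality gives
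\[
|E'-gE'|\leq\frac{|E'-E'|^2}{|E'\cap gE'|}\leq M^{O(1)}|E'|.
\]
Let $A=E'-E'$. The Pl\"unnecke--Ruzsa inequality, applied to $-E'$ and $E'\cup gE'$, shows that $|A+gA|\leq M^{O(1)}|A|$ for the same $g$. Thus $A$ is $M^{O(1)}$-stable, and $M^{-O(1)}N\leq|A|\leq M^{O(1)}N$. As $|V|^\delta\leq N\leq|V|^{2/3}$, this contradicts Proposition~\ref{nostable} when $C$ and $|V|$ are large.
\end{proof}

\subsection{Proof of Fourier decay}

\begin{proof}[Proof of Theorem~\ref{second}]
Let $\mu_0$ and $\nu_0$ be the uniform measures on the orbits of $v$ and $\xi$. The average in \eqref{decay} equals $B(\mu_0,\nu_0)$. Define $\mu_{j+1}=\mu_j\mm\mu_j$ and $\nu_{j+1}=\nu_j\mm\nu_j$, and let $k=\lceil1/\epsilon'\rceil$.

The measures $\mu_j$ are $G$-invariant and their $L^2$ norms do not increase. By \eqref{iota}, $\|\mu_0\|_2^2\leq|V|^{-\delta}$. So repeated use of Lemma~\ref{flatten} gives $\|\mu_k\|_2^2\leq|V|^{-2/3}$. A subgroup of $G$ is irreducible on $V^*$ exactly when it is irreducible on $V$, so the same bound holds for $\nu_k$. Lemma~\ref{bilinear} now yields
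\[
|B(\mu_0,\nu_0)|^{4^k}\leq B(\mu_k,\nu_k)\leq|V|^{1/2-2/3}=|V|^{-1/6}.
\]
This is \eqref{decay} with $\tau=4^{-k}/6$. Finally $k\leq\exp(O(1/\delta))$, which gives the stated value of $\tau$.
\end{proof}

\end{document}
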